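\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mfrak}{\mathfrak{M}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}

\title[Faithful representations of $\SL_3$]{Faithful representations of $\SL_3$ and the moduli of surfaces with $K_X^2=2$ and $\chi(\mathcal O_X)=4$}
\author{Claude}
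\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the field of invariants of every faithful representation of $\SL_3(\CC)$ is purely transcendental, by constructing covariants with values in $\CC^3$ whose equations can be solved linearly.
For ternary octics, this says that the moduli space of surfaces of general type with $K_X^2=2$ and $\chi(\mathcal O_X)=4$ is rational after multiplication with one projective line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first surfaces on the Noether line have $K_X^2=2$ and $\chi(\mathcal O_X)=4$.
They are double planes with an octic branch curve \cite{Hor}, and Anthes \cite{Ant} has shown that this remains true for Gorenstein stable surfaces.
Their moduli space $\Mfrak_{2,4}$ is therefore birational to the moduli space $C(8)$ of plane octics.
As he points out, it is not known whether this space is rational.

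This is an instance of the rationality problem of invariant theory.
For a representation $V$ of a connected group $G$, it asks whether the field $\CC(V)^G$ is purely transcendental.
The stronger projective version asks the same for $\CC(\PP(V))^G$; see B\"ohning's survey \cite{Boe}.
For $\SL_2$, the field $\CC(V)^G$ is always purely transcendental, by the work of Katsylo and Bogomolov \cite{Kat1,Kat2,BK}.
Our main result gives the same answer for $\SL_3$ whenever the centre acts non-trivially.

\begin{theorem}\label{thm:main}
For every faithful finite-dimensional representation $V$ of $\SL_3(\CC)$, the field $\CC(V)^{\SL_3}$ is purely transcendental over $\CC$.
\end{theorem}

\begin{corollary}\label{cor:octic}
The field of invariants of ternary octics is purely transcendental.
Equivalently, $\Mfrak_{2,4}\times\PP^1$ is rational.
\end{corollary}

We do not prove that $\Mfrak_{2,4}$ itself is rational.
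For the irreducible faithful representations which are not spaces of forms, we do obtain the projective statement.
Let $V(a,b)$ be the irreducible representation of highest weight $(a,b)$.
It is faithful if and only if $3\nmid a-b$.

\begin{theorem}\label{thm:proj}
If $a,b\geq1$ and $3\nmid a-b$, then $\PP(V(a,b))/\SL_3$ is rational.
\end{theorem}

Earlier work on $\SL_3$ is mostly about the moduli spaces $C(d)$ of plane curves of degree $d$.
After results of Shepherd-Barron \cite{SB}, Katsylo, and B\"ohning and Graf von Bothmer \cite{BB1}, the computer calculations of B\"ohning, Graf von Bothmer and Kr\"oker \cite{BBK} left fifteen degrees open.
Nine of them are prime to $3$, namely $7$, $8$, $11$, $14$, $16$, $20$, $23$, $26$ and $32$, and Theorem~\ref{thm:main} settles the affine problem for all nine.
Representations with $ab\neq0$ have been treated one at a time, see \cite{BB2}.
The closest general result is due to Bogomolov, B\"ohning and Graf von Bothmer \cite[Theorem~2.3]{BBB2}: if $V$ is irreducible and generically free, then $V/\SL_n\times\PP^n$ is rational.
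In \cite[Section~5]{BBB1}, they expect it to be hard to replace $\PP^n$ by $\PP^1$.
For $n=3$, Theorem~\ref{thm:main} removes the factor altogether.

We use Shepherd-Barron's method of covariants, which fibres $V$ over a smaller representation and solves the equations of a fibre linearly.
In \cite{SB,BB1,BBK}, the smaller representation is a space of quartics or octics.
Thus there are at least $14$ equations, and $V$ has to be large.
We map $V$ to $\CC^3$ or its dual instead.
The projective quotient is then described by two equations, and the affine quotient by only one.
For one equation, it is enough that the covariant is linear in the direction of a highest weight vector.
We construct such covariants from configurations of four flags, five points or seven points in the plane.
The last construction is the one needed for octics.

In Chapter~\ref{sec:covariants} we construct the covariants, and in Chapter~\ref{sec:criterion} we prove the criterion to which they are applied.
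The theorems are deduced in Chapter~\ref{sec:fields}, and Chapter~\ref{sec:further} explains what is left open.
Three short computations are deferred to Appendix~\ref{sec:computations}.
They can be followed by hand.

\subsection{Notations and conventions}
All varieties are complex and irreducible, and all representations are algebraic and of finite dimension.

\subsubsection{Notation}
\begin{itemize}[label=--]
\item $E=\CC^3$ and $G=\SL(E)$. The space of lines in $V$ is $\PP(V)$.
\item $[\ell,\ell',\ell'']$ is the determinant of three vectors in $E$, and $[ijk]=[\ell_i,\ell_j,\ell_k]$.
\item A \emph{flag} is a pair $f=(\ell,p)\in E\times E^*$ with $p(\ell)=0$. The flags form an irreducible quadric cone.
\item $V(a,b)\subset S^aE\otimes S^bE^*$ is the span of the vectors $\ell^ap^b$, where $(\ell,p)$ is a flag. We call these vectors \emph{pure}.
\item $X/H$ is any variety with function field $\CC(X)^H$, and $\sim$ is birational equivalence.
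\item For $0\neq z\in E$, we put $P=\{g\in\GL(E)\mid gz=z\}\cong\GL_2\ltimes\CC^2$. It maps isomorphically onto the stabiliser of $[z]$ in $\PGL(E)$, and it acts linearly on every $V(a,b)$.
\end{itemize}
An automorphism of $G$ interchanges $E$ with $E^*$, and $V(a,b)$ with $V(b,a)$.
Applying it does not change any quotient; we refer to this as \emph{dualising}.

\subsubsection{Rational quotients}
We use the following results; see \cite{PV,CTS} for (Q1)--(Q4).
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Qslice} If $X\to H/H'$ is $H$-equivariant and the fibre $X'$ over the base point is irreducible, then $X/H\sim X'/H'$.
\item\label{Qnoname} (No-name lemma.) If $H$ acts generically freely on $X$ and linearly on $V$, then $(X\times V)/H\sim X/H\times\AA^{\dim V}$.
\item\label{Qtorus} If a torus $T$ acts on $X$, then $X\sim X/T\times\AA^r$ for some $r$.
\item\label{Qspecial} The groups $P$ and $P\times\CC^*$ are special. Hence, if one of them, say $H$, acts generically freely on $X$, then $X$ has an invariant dense open subset which is equivariantly isomorphic to a product $H\times\Sigma$.
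\item\label{Qmiyata} If $H$ acts on $V$ by triangular matrices, then $V/H$ is rational (Miyata \cite{Miy}).
\item\label{Qsl2} $V/\SL_2$ is rational for every representation $V$ of $\SL_2$ \cite{Kat1,Kat2,BK}.
\item\label{Qsmall} $C(4)$ and $C(10)$ are rational \cite{Kat3,BBK}.
\end{enumerate}
We also use that a general plane curve of degree at least $4$ and a general binary form of degree at least $5$ have no non-trivial projective automorphisms.

\section{The covariants}\label{sec:covariants}

Throughout, $F$ is one of the representations $\CC$, $E$, $E^*$.
A \emph{covariant} of degree $k$ is a $G$-equivariant homogeneous polynomial map $\Phi\colon V(a,b)\to F$ of degree $k$.
We write $\tilde\Phi$ for the symmetric multilinear map with $\Phi(v)=\tilde\Phi(v,\dots,v)$.

\subsection{Symbols}
As in the classical symbolic method, we describe $\Phi$ by the values of $\tilde\Phi$ on pure vectors.

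\begin{definition}
A \emph{symbol} of type $(a,b)$ and degree $k$ is a $G$-equivariant symmetric polynomial function $\varphi(f_1,\dots,f_k)$ of $k$ flags, with values in $F$, which has bidegree $(a,b)$ in each flag.
It is \emph{simple} if it vanishes whenever $f_1=f_2$.
\end{definition}

Polynomials of bidegree $(a,b)$ are linear forms on $S^aE\otimes S^bE^*$, and the pure vectors span $V(a,b)$.
Therefore, the rule
\[\varphi(f_1,\dots,f_k)=\tilde\Phi(\ell_1^ap_1^b,\dots,\ell_k^ap_k^b)\]
is a bijection between symbols and covariants.
For $b=0$, a symbol is a function of the vectors $\ell_i$ alone.

A symbol can be multiplied by a $\CC$-valued symbol of the same degree.
The types add up, the product of non-zero symbols is non-zero, and a multiple of a simple symbol is simple.
This way of raising the type is taken from \cite{SB,BB1}, where the multiplier is a power of Aronhold's symbol
\[S=[123][124][134][234]\]
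of type $(3,0)$ and degree $4$.

\begin{lemma}\label{lem:simple}
Suppose that the symbol of $\Phi$ is simple.
\begin{enumerate}[label=\alph*)]
\item If $w$ is pure, then $\Phi$ is affine-linear on every line $v+\CC w$.
\item If $v_2,\dots,v_k$ are pure and $v_0=v_2+\dots+v_k$, then $\Phi(v_0)=0$ and $d\Phi_{v_0}=k!\,\tilde\Phi(-,v_2,\dots,v_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand by multilinearity. Every term containing the same pure vector twice is zero.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $\Phi\colon V(a,b)\to F$ be a covariant of degree $k$ and put
$\mu=2(2a+b)-(k-2)(a+2b)$.
Let $w=\ell^ap^b$ and $w'=\ell^ap'^b$ be pure vectors with the same $\ell$, and consider the map $\tilde\Phi(w,w',-,\dots,-)$.
\begin{enumerate}[label=\alph*)]
\item If $\mu\geq3$, it is zero. In particular, the symbol of $\Phi$ is simple.
\item If $\mu\geq0$ and $F=E$, its values lie in $\CC\ell$.
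\end{enumerate}
\end{lemma}
\begin{proof}
Take a one-parameter subgroup of $G$ with weight $2$ on $\ell$ and weight $-1$ on a complement.
Then $w$ and $w'$ have weight $2a+b$, and all weights of $V(a,b)$ are at least $-(a+2b)$.
So the values are sums of vectors of weight at least $\mu$.
The weights of $E$ are $2,-1,-1$ and those of $E^*$ are $-2,1,1$.
\end{proof}

\subsection{Four flags}
Put $m_{ij}=p_j(\ell_i)$, and let $\sum_{\mathrm{sym}}$ denote the sum over the $24$ permutations of the indices.
We define three symbols of degree $4$:
\begin{align*}
J&=m_{12}m_{21}m_{34}m_{43}+m_{13}m_{31}m_{24}m_{42}+m_{14}m_{41}m_{23}m_{32},\\
A&=\sum\nolimits_{\mathrm{sym}}[234]\,m_{12}m_{23}m_{34}m_{41}\,\ell_1,\\
A'&=\sum\nolimits_{\mathrm{sym}}[234][134][124]\,m_{12}m_{23}m_{34}\,p_1.
\end{align*}
They have types $(1,1)$, $(2,1)$ and $(3,1)$, and values in $\CC$, $E$ and $E^*$, respectively.
Up to a factor, $J$ is the symbol of the invariant $(\operatorname{tr}x^2)^2$ of $\mathfrak{sl}_3$, so $J\neq0$.

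\begin{proposition}\label{prop:four}
Let $a>b\geq1$ and $3\nmid a-b$.
Put $F=E$ if $a-b\equiv1\pmod 3$, and $F=E^*$ otherwise.
There is a simple $F$-valued symbol $\varphi$ of type $(a,b)$ and degree $4$ such that, for general flags $f_2,f_3,f_4$ and general $\ell\in E$, the following holds.
\begin{enumerate}[label=\alph*)]
\item As $f_1$ runs through all flags, the values $\varphi(f_1,f_2,f_3,f_4)$ span $F$.
\item As $f_1$ runs through the flags $(\ell,p)$ with $p\in\ell^\perp$, they span a two-dimensional subspace $\Pi\subset F$.
If $F=E$, then $\ell\notin\Pi$. If $F=E^*$, then $\Pi\neq\ell^\perp$.
\end{enumerate}
\end{proposition}
\begin{proof}
We take $\varphi=AJ^{b-1}S^j$ if $a-b=3j+1$, and $\varphi=A'J^{b-1}S^j$ if $a-b=3j+2$.
For general $f_2,f_3,f_4$ and $\ell$, the scalar factor is non-zero on a dense set of the flags $f_1$ in a), and of those in b).
Thus it does not change the spans, and it suffices to treat $A$ and $A'$.

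The symbol $A'$ is simple by Lemma~\ref{lem:weights}.
The terms of $A$ correspond to oriented $4$-cycles with a starting point, and reversing the orientation changes the sign of the bracket.
If $f_1=f_2$, then $m_{12}=m_{21}=0$, so only the cycle $1324$ and its reverse contribute.
Their coefficients $m_{13}m_{32}m_{24}m_{41}$ and $m_{14}m_{42}m_{23}m_{31}$ agree.
Hence the terms cancel and $A$ is simple.

Property a) is open in $(f_2,f_3,f_4)$.
The conditions that the linear maps $\ell^\perp\to E/\CC\ell$ and $\ell^\perp\to E^*$ given by $A$ and $A'$ are injective are open in $(\ell,f_2,f_3,f_4)$.
Lemma~\ref{lem:flags} exhibits a point at which all of them hold.

It remains to show $\Pi\neq\ell^\perp$ for $A'$.
Otherwise, the linear form $A'(f_1,\dots,f_4)$ would always vanish on $\ell_1$.
By symmetry, it would vanish on all four $\ell_i$, so that $A'=0$. This contradicts a).
\end{proof}

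\subsection{Five points}
Five general points lie on a unique conic, where they define a binary quintic.
We use this to transfer covariants of binary quintics to ternary forms.

Identify $E=S^2\CC^2$, so that $\SL_2$ maps to $G$.
The invariant quadratic form identifies $S^2\CC^2$ with $E^*$ as well.
A quadric $q\in S^2\CC^2$ is orthogonal to a square $u^2$ if and only if $u$ divides $q$.
For $u_1,\dots,u_5\in\CC^2$, put $\Delta=\prod_{i<j}\det(u_i,u_j)$.

\begin{lemma}\label{lem:transfer}
Let $F=\CC$, $E^*$ or $E$, according as $d\equiv0$, $1$ or $2\pmod3$.
Let $\kappa\colon S^5\CC^2\to F$ be a non-zero $\SL_2$-equivariant homogeneous polynomial map of degree $n$, where $2d=n+4m$ and $m\geq0$ is even.
Suppose that
\begin{enumerate}[label=\roman*)]
\item $3m\geq d$, or
\item $3m=d-1$, and $u$ divides $\kappa(h)$ whenever $u^2$ divides the quintic $h$.
\end{enumerate}
Then there is a non-zero $F$-valued symbol of type $(d,0)$ and degree $5$.
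\end{lemma}
\begin{proof}
Put $e=0,-1,1$ for $F=\CC,E^*,E$, so that $w=(5d-e)/3$ is an integer.
Let $\Omega\subset E^5$ be the open set where no bracket $[ijk]$ vanishes.
Each of its points is of the form $(gu_1^2,\dots,gu_5^2)$ with $g\in\GL(E)$, and we put
\[\varphi(gu_1^2,\dots,gu_5^2)=\det(g)^w\,\Delta^m\,g\kappa(u_1\cdots u_5).\]
The conic through the five points is unique, so $(g,u_1,\dots,u_5)$ is determined up to the signs of the $u_i$ and the action of $\GL_2$.
The right-hand side has degree $2d$ in each $u_i$, so the signs do not matter.
It is invariant under $\SL_2$, and also under scalars because $10d=6w+2e$.
Thus $\varphi$ is well defined.
It is regular on the smooth variety $\Omega$, since its pull-back along a surjective morphism is regular.
It is equivariant, symmetric and of degree $d$ in each argument.

We have to show that $\varphi$ has no pole along $[345]=0$.
Let $x,y$ be the basis of $\CC^2$, and use the coordinates on $E$ in which $(x+sy)^2=(1,s,s^2)$.
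Consider the arc
\[\ell_j=(1,s_j,\varepsilon s_j^2)\quad(j=1,2),\qquad \ell_i=(\varepsilon,s_i,s_i^2)\quad(i=3,4,5).\]
Up to $\GL(E)$ and rescaling of the five vectors, a general point of the divisor is the point $\varepsilon=0$ of such an arc with general $s_1,\dots,s_5$.
To see this, make the line through $\ell_3,\ell_4,\ell_5$ and the line through $\ell_1,\ell_2$ into coordinate lines.
So it suffices to show that $\varphi$ stays bounded as $\varepsilon\to0$.

Put $g=\operatorname{diag}(\varepsilon,1,1)$, $u_j=x+\varepsilon s_jy$ and $u_i=x+s_iy$.
Then $\ell_j=\varepsilon^{-1}gu_j^2$ and $\ell_i=gu_i^2$.
Therefore, along the arc,
\[\varphi=\varepsilon^{-(d+e)/3}\,\Delta^m\,g\kappa(u_1\cdots u_5),\]
and $\Delta$ is divisible by $\varepsilon$.
On $\CC$ and on $E$, the operator $g$ is bounded, and i) gives $3m\geq d+e$ by the congruence on $d$.
On $E^*$, it is $\operatorname{diag}(\varepsilon^{-1},1,1)$.
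Here, i) gives $3m\geq d+2$, which compensates for the additional pole.
In case ii), the first coordinate of $\kappa(u_1\cdots u_5)\in E^*$ is its pairing with $x^2$.
This vanishes at $\varepsilon=0$, where $u_1=u_2=x$, and again the pole cancels.
\end{proof}

\subsection{Seven points}
For octics, the previous lemma gives nothing, and we pass to degree $7$.

\begin{lemma}\label{lem:seven}
There is a non-zero simple $E^*$-valued symbol of type $(8,0)$ and degree $7$.
\end{lemma}
\begin{proof}
Let $T$ be the space of homogeneous quadratic maps $\theta\colon E\to E$ modulo the maps $\xi\mapsto\lambda(\xi)\xi$ with $\lambda\in E^*$.
It has dimension $15$.
For $\ell\neq0$, the requirement $\theta(\ell)\in\CC\ell$ consists of two linear conditions.
Their wedge product is, up to a scalar, the $2$-form
\[\omega_\ell(\theta,\theta')=[\ell,\theta(\ell),\theta'(\ell)]\]
on $T$, which is decomposable and of degree $5$ in $\ell$.
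These are the forms behind the two-form trick for quintics in \cite{SB}.
Put
\[\Theta=\omega_{\ell_1}\wedge\dots\wedge\omega_{\ell_7}\in\Lambda^{14}T^*\cong T.\]
This is equivariant and symmetric, and it vanishes for $\ell_1=\ell_2$.
It is non-zero exactly if the $14$ conditions are independent, and then it spans their space of solutions.
For $v\in E$, the cubic
\[C_v(\xi)=[v,\xi,\Theta(\xi)]\in S^3E^*\]
vanishes at $\ell_1,\dots,\ell_7$.

We claim that, for seven general points, the $C_v$ are all the cubics through them.
As the latter form a three-dimensional space, we only need one configuration for which $v\mapsto C_v$ is injective.
Take the seven non-zero vectors with coordinates in $\{0,1\}$, and let $e_1,e_2,e_3$ be the standard basis.
A solution $\theta$ has a unique representative with $\theta(e_i)=0$ for all $i$.
The points $e_i+e_j$ force $\theta(\xi)=\sum_{i<j}c_{ij}\xi_i\xi_j(e_i+e_j)$, and the point $e_1+e_2+e_3$ forces the $c_{ij}$ to be equal.
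So the solutions form a line, which is spanned by the class of $(\xi_1^2,\xi_2^2,\xi_3^2)$.
The resulting cubics $\xi_i\xi_j(\xi_i-\xi_j)$ are independent, which proves the claim.

Next, consider
\begin{equation}\label{eq:nu}
\nu=\sum_{i<j<k}[ijk]^2\,S_{ijk}\,\ell_i\ell_j\ell_k\in S^3E,
\end{equation}
where $S_{ijk}$ is Aronhold's symbol evaluated at the four remaining points.
This is equivariant, symmetric and of degree $3$ in each point.
Thus the linear form $\varphi\colon v\mapsto\langle\nu,C_v\rangle$ is a simple symbol of type $(8,0)$ and degree $7$.
By the claim, $\varphi$ is non-zero if $\nu,\ell_1^3,\dots,\ell_7^3$ are linearly independent for general points.
This is an open condition, and it is satisfied in Lemma~\ref{lem:nu}.
\end{proof}

\begin{proposition}\label{prop:forms}
Let $d\geq5$, $3\nmid d$ and $d\neq10$.
Then there is a non-zero simple symbol of type $(d,0)$ and degree $5$ or $7$, with values in $E$ or $E^*$.
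\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:transfer} to the four maps of Lemma~\ref{lem:quintic}, as follows.
\begin{center}
\begin{tabular}{ccccc}
\toprule
$d$ & $F$ & $n$ & $m$ & Condition\\
\midrule
$5$ & $E$ & $2$ & $2$ & i)\\
$6$ & $\CC$ & $4$ & $2$ & i)\\
$7$ & $E^*$ & $6$ & $2$ & ii)\\
$16$ & $E^*$ & $8$ & $6$ & i)\\
\bottomrule
\end{tabular}
\end{center}
Multiplying with powers of the second symbol, we reach the degrees $d=5+6j$, $7+6j$ and $16+6j$ for all $j\geq0$.
These symbols are simple by Lemma~\ref{lem:weights}, where $\mu=d$.

The symbols $[123]^6$ and $S^2$ define non-zero invariants of sextics of degrees $3$ and $4$.
The product of these two invariants is a non-zero invariant of degree $7$.
Multiplying the symbol of Lemma~\ref{lem:seven} with powers of its symbol, we reach the degrees $d=8+6j$.
\end{proof}

\section{A rationality criterion}\label{sec:criterion}

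In this chapter, we fix $0\neq z\in E$ and its stabiliser $P$.
A covariant with values in $E$ or $E^*$ reduces the group from $G$ to $P$.
The advantage, also exploited in \cite{BBB2}, is that $V(a,b)$ has small quotients as a $P$-module.

\subsection{Generically free quotients}

\begin{lemma}\label{lem:levelone}
If $P$ acts linearly on $Q$ and generically freely on $\PP(Q)$, then $\PP(Q)/P\times\AA^1$ is rational.
\end{lemma}
\begin{proof}
Let $B\subset P$ be a Borel subgroup, so that $B\backslash P\cong\PP^1$.
By \ref{Qspecial}, we have $\PP(Q)/B\sim\PP(Q)/P\times\PP^1$.
The left-hand side is $Q/(B\times\CC^*)$, which is rational by \ref{Qmiyata}.
\end{proof}

\begin{lemma}\label{lem:free}
Let $V=V(a,b)$, where
\[\text{i) } a\geq2,\ b\geq1,\qquad\text{ii) } a=1,\ b\geq3,\qquad\text{iii) } a=0,\ b\geq5,\quad\text{or}\quad\text{iv) } a\geq5,\ b=0.\]
Then there is a $P$-submodule $N\subset V$ with $\dim N\geq3$ such that $P$ acts generically freely on $\PP(V/N)$.
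It contains the pure vectors of all flags $(z,p)$.
If $b\geq3$, it also contains those of all flags $(\ell,p)$ with $p(z)=0$.
\end{lemma}
\begin{proof}
Put $U=E/\CC z$.
In the cases i), ii), iii), let $c=1,2,4$, respectively, and let $N$ be the kernel of the $P$-equivariant linear map
\[V\to Q=S^aU\otimes S^cE^*,\qquad \ell^ap^b\mapsto p(z)^{b-c}\,\bar\ell^ap^c.\]
If $p(z)\neq0$, every $\bar\ell\in U$ lifts to $\ker p$; so the map is surjective.
The formula shows that $N$ contains the stated vectors, and $\dim V=\frac12(a+1)(b+1)(a+b+2)$ gives $\dim N\geq6$.
Let $g\in P$ fix a general point of $\PP(Q)$.

In case i), this point is the class of an injective linear map $\psi\colon E\to S^aU$.
The binary form $h=\psi(z)$ has distinct roots.
Hence its stabiliser $\Gamma\subset\PGL(U)$ has dimension at most $1$ and consists of semisimple elements.
The image $\bar g\in\GL(U)$ of $g$ represents an element of $\Gamma$, and the induced map $\bar\psi\in\Hom(U,S^aU/\CC h)$ is an eigenvector of $\bar g$.
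A non-trivial element of $\Gamma$ has two distinct eigenvalues on $U$, so its eigenspaces in this $2a$-dimensional space have dimension at most $a$.
All these eigenspaces together sweep out a set of dimension at most $a+1<2a$.
Since $\bar\psi$ is general, $\bar g$ is a scalar.
Then $\psi\circ g^{-1}$ is proportional to $\psi$, so $g$ is a scalar, and $gz=z$ gives $g=1$.

In case ii), the point defines a general pencil of conics.
Its stabiliser in $\PGL(E)$ is finite, as it permutes the four base points.
Since $[z]$ is general with respect to the pencil, $g=1$.
In case iii), the point is a general quartic, and again $g=1$.

In case iv), let $N=z^2S^{a-2}E$ and complete $z$ to a basis $x,y,z$.
Suppose that $g$ fixes the class of $h_0+zh_1$ in $\PP(V/N)$, where $h_0,h_1$ are general forms in $x,y$.
As $h_0$ has no automorphisms, $gx=sx+\alpha z$ and $gy=sy+\beta z$.
Then $g$ maps $h_0+zh_1$ to
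\[s^ah_0+s^{a-1}z\,(h_1+\alpha\,\partial_xh_0+\beta\,\partial_yh_0)\pmod N.\]
The forms $h_1$, $\partial_xh_0$ and $\partial_yh_0$ are independent, so $s=1$ and $\alpha=\beta=0$.
\end{proof}

\subsection{Solving the equations of a fibre}
Let $F=E$ or $E^*$, and let $F_0\subset F$ be the $P$-invariant subspace $\CC z$ or $z^\perp$, respectively.
Its codimension $r$ is $2$ in the first case and $1$ in the second.
The following is a version of the method of covariants, cf.\ \cite[Section~3]{BBK}.

\begin{proposition}\label{prop:criterion}
Let $V=V(a,b)$ and $N\subset V$ be as in Lemma~\ref{lem:free}, and let $\Phi\colon V\to F$ be a covariant.
Suppose that there are an $r$-dimensional linear subspace $W\subset N$ and a vector $v_0\in V$ such that:
\begin{enumerate}[label=\arabic*.]
\item The map $\Phi\bmod F_0$ is affine-linear on every coset of $W$.
\item $\Phi(v_0)=0$, and $d\Phi_{v_0}$ induces an isomorphism $W\to F/F_0$.
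\item The rank of $d\Phi_{v_0}\colon V\to F$ is greater than $r$.
\end{enumerate}
Then the following holds.
\begin{enumerate}[label=\alph*)]
\item If $F=E$, then $\PGL(E)$ acts generically freely on $\PP(V)$, and $\PP(V)/G$ is rational.
\item If $F=E^*$ and $\PGL(E)$ acts generically freely on $\PP(V)$, then $\PP(V)/G\times\PP^1$ is rational.
\end{enumerate}
\end{proposition}
\begin{proof}
The open set $\{\Phi\neq0\}\subset\PP(V)$ maps equivariantly to the homogeneous space $\PP(F)$.
This map is a Zariski locally trivial fibration, so its fibres are irreducible.
Hence the pre-image $Z$ of $\PP(F_0)$ is irreducible, too.
Let
\[\hat Z=\{v\in V\mid 0\neq\Phi(v)\in F_0\}\]
be the cone over it. We first show that $Z/P$ is rational.

Let $\delta(v)$ be the determinant of the linear part of $\Phi\bmod F_0$ on $v+W$.
It is a polynomial function on $V/W$, and $\delta(v_0)\neq0$.
By Cramer's rule, the set
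\[Y=\{v\in V\mid\delta(v)\neq0,\ \Phi(v)\in F_0\}\]
projects isomorphically onto an open subset of $V/W$.
So $Y$ is irreducible of codimension $r$, and it contains $v_0$.
By the third assumption, the zero locus of $\Phi$ has codimension greater than $r$ at $v_0$.
Therefore, $Y^\circ=Y\cap\hat Z$ is non-empty.
It is open in $\hat Z$, and it embeds as an open subset into $V/W$.

In particular, $\hat Z$ dominates $Q=V/N$.
The group $H=P\times\CC^*$ acts generically freely on $Q$, hence also on $\hat Z$.
By \ref{Qspecial}, $Q$ has an invariant open subset $H\times\Sigma$.
For $h\in H$, let $\hat Z_h\subset\hat Z$ be the pre-image of $\{h\}\times\Sigma$.
The pre-image of $H\times\Sigma$ is isomorphic to $H\times\hat Z_h$.
Thus $\hat Z_h$ is irreducible and birational to $\hat Z/H=Z/P$.
Choose $h$ such that $\hat Z_h$ meets $Y^\circ$.
The intersection is isomorphic to an open subset of the pre-image of $\{h\}\times\Sigma$ in $V/W$.
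Hence
\[Z/P\sim\Sigma\times N/W\sim\PP(Q)/P\times\AA^{\dim N-r},\]
and this is rational by Lemma~\ref{lem:levelone}, because $\dim N\geq3$.

If $F=E$, then $Z$ is the fibre over $[z]$, so $\PP(V)/G\sim Z/P$ by \ref{Qslice}.
The stabiliser in $\PGL(E)$ of a point of $Z$ lies in $P$, and we have seen that $P$ acts generically freely on $Z$. This proves a).

If $F=E^*$, let $Z'$ be the fibre over a point of the line $\PP(z^\perp)$, and let $P'\subset\PGL(E)$ be the stabiliser of this point.
By \ref{Qslice}, $\PP(V)/G\sim Z'/P'$ and $Z/P\sim Z'/(P\cap P')$.
The group $P'$ is isomorphic to $P$, it acts generically freely on $Z'$, and $(P\cap P')\backslash P'\cong\PP^1$.
So \ref{Qspecial} gives $Z/P\sim\PP(V)/G\times\PP^1$, which proves b).
\end{proof}

\section{The fields of invariants}\label{sec:fields}

\subsection{The irreducible representations}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
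After dualising, we may assume $a>b\geq1$.
Let $\Phi$ be the covariant of Proposition~\ref{prop:four}, and let $v_0$ be the sum of the pure vectors of three general flags $f_2,f_3,f_4$.
By Lemma~\ref{lem:simple} and Proposition~\ref{prop:four}~a), $\Phi(v_0)=0$ and $d\Phi_{v_0}$ has rank $3$.

Suppose that $a-b\equiv1\pmod3$, so that $F=E$.
Let $z$ be the general vector $\ell$ of Proposition~\ref{prop:four}.
Choose two pure vectors $z^ap^b$ and $z^ap'^b$ whose images under $d\Phi_{v_0}$ span $\Pi$, and let $W$ be their span.
Then $W\subset N$, and $W\to E/\CC z$ is an isomorphism because $z\notin\Pi$.
By Lemma~\ref{lem:weights}~b), where $\mu=2(a-b)$, the map $\Phi\bmod\CC z$ is affine-linear on the cosets of $W$.
Thus Proposition~\ref{prop:criterion}~a) applies.

If $a-b\equiv2\pmod3$, we dualise once more, and obtain a covariant $\Phi\colon V(b,a)\to E$ with $b\geq1$ and $a\geq3$.
Proposition~\ref{prop:four}~b) now says that, for general $p\in E^*$, the images under $d\Phi_{v_0}$ of the pure vectors $\ell^bp^a$ with $\ell\in\ker p$ span a plane $\Pi\neq\ker p$.
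Choose $z\in\ker p\setminus\Pi$, and let $W$ be spanned by two of these pure vectors whose images span $\Pi$.
Then $W\subset N$ by the last statement of Lemma~\ref{lem:free}, and $W\to E/\CC z$ is an isomorphism.
By the dual of Lemma~\ref{lem:weights}~a), where $\mu=2(a-b)\geq4$, the map $\Phi$ is affine-linear on the cosets of $W$.
Again, Proposition~\ref{prop:criterion}~a) applies.
\end{proof}

\begin{proposition}\label{prop:irreducible}
Let $V$ be an irreducible faithful representation other than $E$, $S^2E$ and their duals.
Then $G$ acts generically freely on $V$, and $V/G\sim\PP(V)/G\times\PP^1$ is rational.
\end{proposition}
\begin{proof}
The group $\PGL(E)$ acts generically freely on $\PP(V)$.
This is classical for forms of degree $d\geq4$, and for $ab\neq0$ it was obtained in the preceding proof.
The centre acts faithfully by scalars, so $G$ acts generically freely on $V$.
By \ref{Qtorus} and a comparison of dimensions, $V/G\sim\PP(V)/G\times\PP^1$.
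In view of Theorem~\ref{thm:proj} and \ref{Qsmall}, we are left with forms of degree $d\geq5$, $d\neq10$.

Let $\varphi$ be the symbol of Proposition~\ref{prop:forms}, and let $k\in\{5,7\}$ be its degree.
After dualising, it has values in $E^*$, and $V$ is $S^dE$ or $S^dE^*$.
Let $f_1,\dots,f_k$ be general flags with pure vectors $v_1,\dots,v_k$.
Put $W=\CC v_1$ and $v_0=v_2+\dots+v_k$.

We first choose $z$ such that $W\subset N$ and $\varphi(f_1,\dots,f_k)(z)\neq0$.
If $V=S^dE$, we take $z=\ell_1$.
Indeed, if $\varphi$ always vanished on $\ell_1$, it would vanish on all $\ell_i$ and be zero.
If $V=S^dE^*$, then $\varphi$ is not a multiple of $p_1$, for otherwise it would be a multiple of $p_2$ as well.
So we can take $z\in\ker p_1$.

By Lemma~\ref{lem:simple}, the first two assumptions of Proposition~\ref{prop:criterion} hold.
If $d\Phi_{v_0}$ had rank $1$, the rational map $[\varphi]$ to $\PP(E^*)$ would not depend on its first argument.
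By symmetry, it would be constant, but $G$ has no fixed point in $\PP(E^*)$.
So the third assumption holds as well, and Proposition~\ref{prop:criterion}~b) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:octic}]
By \cite{Hor} or \cite[Theorem~3.3]{Ant}, we have $\Mfrak_{2,4}\sim\PP(S^8E^*)/G$.
Apply Proposition~\ref{prop:irreducible} to $S^8E^*$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The representation $V$ has a faithful irreducible summand.
If it has one as in Proposition~\ref{prop:irreducible}, we conclude by \ref{Qnoname}.
Otherwise, after dualising, we are in one of the following cases.

\emph{The case $V=S^2E\oplus V'$.}
The group $G$ has a dense orbit in $\PP(S^2E)$, with stabiliser $\SO_3\times\mu_3$.
By \ref{Qslice}, $V/G\sim(\CC\oplus V')/(\SO_3\times\mu_3)$.
The coordinate $t$ on $\CC$ is fixed by $\SO_3$, and $\mu_3$ acts on it by a faithful character.
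Rescaling each summand of $V'$ by a suitable power of $t$, we make $\mu_3$ act trivially on $V'$.
Thus $V/G\sim\AA^1\times V'/\SO_3$, which is rational by \ref{Qsl2}.

\emph{The case $V=E\oplus E^*\oplus V'$.}
There is a dense orbit in $E\times\PP(E^*)$ with stabiliser $\SL_2$.
So $V/G\sim(\CC\oplus V')/\SL_2$ is rational by \ref{Qsl2}.

\emph{The case $V=E\oplus E\oplus V'$.}
There is a dense orbit in $E\oplus E$ with unipotent stabiliser, and we conclude by \ref{Qslice} and \ref{Qmiyata}.

\emph{The case $V=E\oplus V'$, where the centre acts trivially on $V'$.}
If $V'$ is trivial, then $V/G\sim V'$.
Otherwise, let $V_1\subset V'$ be a non-trivial irreducible summand.
We claim that $P$ acts generically freely on $\PP(V_1)$; equivalently, that $\PGL(E)$ acts generically freely on $\PP(E)\times\PP(V_1)$.
This follows from Lemma~\ref{lem:free}, unless $V_1$ is $V(1,1)$, $V(3,0)$ or $V(0,3)$.
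For these, the stabiliser in $\PGL(E)$ of a general point of $\PP(V_1)$ is a maximal torus or a finite group, and either one acts generically freely on $\PP(E)$.

Consequently, $G$ acts generically freely on $E\oplus V_1$.
By \ref{Qtorus}, applied to the two scalings, and by \ref{Qslice},
\[(E\oplus V_1)/G\sim\PP(V_1)/P\times\AA^2.\]
This is rational by Lemma~\ref{lem:levelone}, and \ref{Qnoname} takes care of the remaining summands.
\end{proof}

\section{Further remarks and questions}\label{sec:further}

\subsection{The moduli space $\Mfrak_{2,4}$}
By Corollary~\ref{cor:octic}, either $\Mfrak_{2,4}$ is rational, or it is an irrational variety whose product with a line is rational.
Our method does not decide between the two.
The covariant of Lemma~\ref{lem:seven} is affine-linear in each direction $\ell^8$ separately.
This solves one equation, whereas Proposition~\ref{prop:criterion}~a) needs two equations which are jointly linear on a plane.

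\begin{question}
Can the factor $\PP^1$ in Corollary~\ref{cor:octic} be removed?
\end{question}

\subsection{Beyond faithful representations}
If the centre of $G$ acts trivially on $V$, then every covariant with values in $E$ or $E^*$ is zero.
So we obtain nothing for plane curves of degree divisible by $3$.
The first open case in \cite{BBK} belongs to the double planes which are K3 surfaces.

\begin{question}
Is the field of invariants of ternary sextics purely transcendental?
\end{question}

\appendix
\section{The explicit computations}\label{sec:computations}

Let $e_1,e_2,e_3$ be the standard basis of $E$.
In the first lemma, the indices of $e$, $s$ and $t$ are read modulo $3$.

\begin{lemma}\label{lem:flags}
Let $f_2=(e_1,e_3^*)$, $f_3=(e_2,e_1^*)$, $f_4=(e_3,e_2^*)$ and $f_1=(\sum s_ie_i,\sum t_ie_i^*)$, where $\sum s_it_i=0$. Then
\[A=-2\sum_i s_is_{i+1}t_{i+1}\,e_i,\qquad A'=\sum_i s_{i+1}s_{i+2}\,(2s_{i+1}t_{i+1}-3s_it_i)\,e_i^*.\]
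As $f_1$ varies, these values span $E$ and $E^*$, respectively.
For $\ell_1=e_1+e_2+e_3$, the linear maps $\ell_1^\perp\to E/\CC\ell_1$ and $\ell_1^\perp\to E^*$ given by $A$ and $A'$ are injective.
\end{lemma}
\begin{proof}
The only non-zero $m_{ij}$ with $i,j\geq2$ are $m_{23}=m_{34}=m_{42}=1$. Furthermore,
\[(m_{12},m_{13},m_{14})=(s_3,s_1,s_2),\qquad(m_{21},m_{31},m_{41})=(t_1,t_2,t_3),\]
and $[234]=1$, $[134]=s_1$, $[124]=-s_2$, $[123]=s_3$.
The cyclic permutation of the $e_i$ lies in $G$ and permutes $f_2,f_3,f_4$.

Three oriented cycles contribute to $A$, namely $1234$ and its two images under this symmetry.
The four starting points of $1234$ give
\[s_3t_3\,(\ell_1+s_1e_1-s_2e_2+s_3e_3)=2s_3t_3\,(\ell_1-s_2e_2).\]
In the sum over the three cycles, the multiples of $\ell_1$ cancel.

The terms of $A'$ correspond to paths through the four indices.
Three paths starting at $1$ contribute, each of them $-s_1s_2s_3\,p_1$.
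The contributing paths starting at $2$ are $2134$, $2314$ and $2341$. They give
\[s_1s_2\,(s_1t_1-s_2t_2-s_3t_3)\,e_3^*=2s_1^2s_2t_1\,e_3^*,\]
and the others follow by symmetry. This proves the formulas.

In either formula, the three coefficients are non-zero functions of the flag $f_1$ with distinct weights for the diagonal torus.
So they are linearly independent, which gives the spans.
For $s=(1,1,1)$, the two maps are $(t_i)\mapsto(-2t_{i+1})$ and $(t_i)\mapsto(2t_{i+1}-3t_i)$.
Both are injective, and the image of the plane $\sum t_i=0$ under the first does not contain $(1,1,1)$.
\end{proof}

\begin{lemma}\label{lem:quintic}
The binary quintic has a non-zero invariant of degree $4$, and non-zero covariants with values in $S^2\CC^2$ of degrees $2$, $6$ and $8$.
The one of degree $6$ can be chosen such that it is divisible by $u$ whenever the quintic is divisible by $u^2$.
\end{lemma}
\begin{proof}
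For $h=\sum\binom5k c_kx^{5-k}y^k$, put $h_k=c_kx+c_{k+1}y$.
Up to a common factor, these are the fourth partial derivatives of $h$.
We use the classical covariants
\[q=h_0h_4-4h_1h_3+3h_2^2,\qquad\gamma=\det(h_{i+j})_{0\leq i,j\leq2},\qquad\tau=\gamma_{xx}\gamma_{yy}-\gamma_{xy}^2\]
of degrees $2$, $3$ and $6$, and the discriminant $D$ of the quadric $q$, which has degree $4$.

Up to $\GL_2$, a general quintic with a double factor has $c_0=c_1=c_3=0$ and $c_2=1$.
The double factor is then $y^2$, and
\begin{align*}
q&=3x^2-4c_4y^2, & D&=48c_4,\\
\gamma&=-x^3+c_4xy^2-c_5y^3, & \tau&=-12c_4x^2+36c_5xy-4c_4^2y^2.
\end{align*}
Thus $12\tau+Dq=48y\,(9c_5x-5c_4^2y)$ is the required covariant of degree $6$.
Since $q$ and $\tau$ are not proportional, their Jacobian is a non-zero covariant of degree $8$.
\end{proof}

\begin{lemma}\label{lem:nu}
Let $(a_1,a_2,a_3)=(-1,0,1)$ and $(b_1,b_2,b_3)=(-2,0,2)$. Consider the seven vectors
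\[X_i=(0,1,a_i),\qquad Y_j=(1,0,b_j),\qquad O=(1,1,0).\]
Their cubes and the element $\nu$ of \eqref{eq:nu} are linearly independent.
\end{lemma}
\begin{proof}
No five of the points are collinear, so they impose independent conditions on cubics \cite[Proposition~1]{EGH}; that is, their cubes are independent.
The cubic $C=\xi_1^2\xi_2-\xi_1\xi_2^2$ vanishes at all of them.
Hence it suffices to show $\langle\nu,C\rangle\neq0$, where $S^3E$ acts on cubics by differentiation.

Aronhold's symbol vanishes if three of its four arguments are collinear.
So a triple contributes to \eqref{eq:nu} only if it contains some $X_i$ and some $Y_j$.
For any choice of indices,
\[\langle XYO,C\rangle=0,\qquad\langle XYY,C\rangle=2,\qquad\langle XXY,C\rangle=-2.\]
Write $\{i,k,m\}=\{j,l,n\}=\{1,2,3\}$, $\alpha_i=(a_k-a_m)^2$ and $\beta_j=(b_l-b_n)^2$.
The brackets are
\begin{gather*}
[X_k,X_m,Y_j]=[X_k,X_m,O]=a_m-a_k,\qquad[X_i,Y_j,O]=a_i+b_j,\\
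[Y_l,Y_n,X_i]=[Y_l,Y_n,O]=b_l-b_n.
\end{gather*}
Therefore, the coefficients of $X_iY_lY_n$ and of $X_kX_mY_j$ in \eqref{eq:nu} are
\[\alpha_i\beta_j(a_k+b_j)(a_m+b_j)\qquad\text{and}\qquad\alpha_i\beta_j(a_i+b_l)(a_i+b_n).\]
Since $\sum a_i=\sum b_j=0$, their difference is
\[\alpha_i\beta_j\bigl((a_ka_m-a_i^2)-(b_lb_n-b_j^2)\bigr)=\alpha_i\beta_j(-1+4).\]
With $\sum\alpha_i=6$ and $\sum\beta_j=24$, we obtain $\langle\nu,C\rangle=2\cdot3\cdot6\cdot24\neq0$.
\end{proof}

\end{document}
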